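# The secondary term in the counting function of quartic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of $S_4$-quartic fields of absolute discriminant at most $X$ is $c_1X+c_2X^{5/6}+O(X^{59/71+\epsilon})$, and that the same holds with finitely many local conditions. The secondary term was previously known only for smoothed counts. The main new tool is a lattice point estimate, uniform in the lattice, that uses the third derivative of the discriminant of a pair of ternary quadratic forms.

## 1. Introduction

Let $\mathcal S$ be a finite set of places of $\mathbb Q$. For $v\in\mathcal S$ let $\Sigma_v$ be a nonempty set of quartic étale $\mathbb Q_v$-algebras. Let $\mathcal F$ be the set of isomorphism classes of quartic fields $K$ whose Galois closure has group $S_4$ and which satisfy $K\otimes\mathbb Q_v\in\Sigma_v$ for all $v\in\mathcal S$. Put
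$$\mathcal N_\Sigma(X)=\#\{K\in\mathcal F:|D_K|\le X\}.$$

### Previous results

For cubic fields, a secondary term of order $X^{5/6}$ was established by Bhargava–Shankar–Tsimerman [BST] and Taniguchi–Thorne [TT1]. For quartic fields, Bhargava [B2] found the main term. The best published error term known to me is $O(X^{23/24+\epsilon})$, due to Belabas–Bhargava–Pomerance [BBP]. Taniguchi–Thorne [TT2] and Hough [H] computed the finite Fourier transforms that arise in the quartic sieve.

Shankar and Tsimerman ([ST1], [ST2, Theorem 1]) obtained the secondary term for *smoothed* counts. For fixed $\psi\in C_c^\infty(0,\infty)$ they proved
$$\sum_{K\in\mathcal F}\psi\Big(\frac{|D_K|}X\Big)=C_1(\Sigma)X\int_0^\infty\!\psi(t)\,dt+C_{5/6}(\Sigma)X^{5/6}\int_0^\infty\!\psi(t)t^{-1/6}dt+O(X^{13/16+\epsilon}).\tag{1.1}$$
Here $C_1(\Sigma)$ is Bhargava's constant. With no local conditions it equals $\frac5{24}\prod_p(1+p^{-2}-p^{-3}-p^{-4})$. The constant $C_{5/6}(\Sigma)$ is given explicitly in [ST2] in terms of $\zeta(1/3)$, $\zeta(2/3)$ and two Euler products.

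They left the sharp count open, and explained the obstacle in remark (c) at the end of [ST1, §1]. The problem is a lattice point count in dimension 12. If the discriminant is replaced by the sixth power of an integral quadratic form, the zeta function has a similar functional equation, but the counting function has jumps of size $X^{5/6}$. A proof must therefore use some further property of the discriminant.

### The new result

**Theorem 1.** *For every $\Sigma$ and every $\epsilon>0$,*
$$\mathcal N_\Sigma(X)=C_1(\Sigma)X+\tfrac65C_{5/6}(\Sigma)X^{5/6}+O_{\Sigma,\epsilon}(X^{59/71+\epsilon}).$$

Note that $59/71=5/6-1/426$. The number of $D_4$-quartic fields is $cX+O(X^{3/4+\epsilon})$ by [CDO], and the other Galois groups contribute $O(X^{4/5})$ (see §2). This gives the following.

**Corollary 2.** *The number of all quartic fields with $|D_K|\le X$ is $c_1X+c_2X^{5/6}+O(X^{59/71+\epsilon})$, with explicit constants $c_1,c_2$. Moreover, $\mathcal N_\Sigma(X+h)-\mathcal N_\Sigma(X)\sim C_1(\Sigma)h$ whenever $X^{59/71+\epsilon}\le h\le X$.*

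### Method

We write the difference between a sharp and a smooth cutoff as a sum of oscillating pieces, of frequency $T\le X^{12/71}$ in the variable $\log|D_K|$. For small $T$ the Sato–Shintani functional equation suffices (§6).

For large $T$ we need cancellation in the dual sum. We show that the cubic Taylor term of the twelfth root of the discriminant has a critical locus of dimension at most 5. For the square root of a quadratic form in 12 variables this dimension is 10. In §3 we turn this fact into a lattice point estimate, using van der Corput's method and an argument of Davenport [D] and Rydin Myerson [RM]. In §7 we sum that estimate over the lattices of the maximality sieve and integrate it over a fundamental domain.

The splitting of the sieve into index $p$ and higher index follows [ST1]. Averaging over the fundamental domain is Bhargava's method [B2].

## 2. Notation and quoted results

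Write $e(t)=e^{2\pi it}$. Implied constants may depend on $\epsilon$, on $\Sigma$ and on fixed families of test functions. The value of $\epsilon$ may change from line to line.

Let $V$ be the space of pairs $x=(A,B)$ of ternary quadratic forms, with $A=\sum_{i\le j}a_{ij}u_iu_j$ and $B=\sum_{i\le j}b_{ij}u_iu_j$. Let
$$G=\{(g_2,g_3)\in \mathrm{GL}_2\times \mathrm{GL}_3:\det g_2\det g_3=1\}.$$
This group has the same image in $\mathrm{GL}(V)$ as $\mathrm{GL}_2\times\mathrm{GL}_3$. Let $\Delta(x)$ be the discriminant of the resolvent cubic $4\det(uA+vB)$. It has degree 12, and $\Delta(gx)=\chi(g)\Delta(x)$ with $\chi(g)=(\det g_3)^2$. We call $x$ *nonsingular* if $\Delta(x)\ne0$.

We identify $V$ with its dual by the positive definite pairing of [TT2], which satisfies $[gx,g^{-T}y]=[x,y]$.

Let $\Lambda\subset V(\mathbb R)$ be a lattice with successive minima $\lambda_i$, and put $n_\Lambda(r)=\#\{x\in\Lambda:|x|\le r\}$. We use the standard facts that every ball of radius $r$ contains $O(n_\Lambda(r))$ points of $\Lambda$, and that
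$$n_\Lambda(r)\asymp\prod_i\max(1,r/\lambda_i)\asymp\frac{r^{12}}{\det\Lambda}\,n_{\Lambda^*}(1/r).\tag{2.1}$$

Besides (1.1), we quote the following results.

**(Q1) Parametrization** ([B1], [WY], [W]). Over $\mathbb Z$, $\mathbb Z_p$ or a field of characteristic 0, the nonsingular $G$-orbits correspond to pairs consisting of an order $\mathcal O_x$ in a quartic étale algebra $K$ and a cubic resolvent ring. Discriminants and automorphism groups are preserved.

An order of content $c$ has $\sum_{d\mid c}d$ resolvents. Thus $\mathcal O_K$ corresponds to a single orbit $x_K$. In general $\Delta(x)=n^2D_K$, where $n=[\mathcal O_K:\mathcal O_x]$ is the *index* of $x$. If $K$ is an $S_4$-field, then $\det A\neq0$ and the forms $A,B$ have no common rational zero. There are three nonsingular real orbits $V^{(i)}$.

**(Q2) Maximality** ([B1, §4]; see also [H, §2]). Let $p>3$. A nonsingular $x\in V(\mathbb Z_p)$ is nonmaximal if and only if it lies in a $G(\mathbb Z_p)$-translate of one of the lattices
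$$\begin{aligned}L_0&:\ p\mid A, & L_1&:\ p^2\mid a_{11},\ \ p\mid a_{12},a_{13},b_{11},\\ L_2&:\ p\mid a_{11},a_{12},a_{22},b_{11},b_{12},b_{22},\qquad & L_3&:\ p^2\mid a_{11},a_{12},a_{22},\ \ p\mid a_{13},a_{23}.\end{aligned}$$
As in [TT2], a pair modulo $p$ has type (D), (C) or (B) if the two forms are linearly dependent, have a common linear factor, or are binary forms in the same two variables. These types lie in translates of $L_0$, $L_2$ and $L_1$ respectively.

Let $1_{\rm nm}$ be the indicator function of the union of all these translates. By [H, Theorem 1], it is a linear combination of additive characters of $V(\mathbb Z/p^2\mathbb Z)$ whose coefficients have $\ell^1$-norm $O(p^5)$.

**(Q3) Functional equation** ([SS]; see also [ST1, §3]). Let $\phi$ be a periodic $G(\mathbb Z)$-invariant function on $V(\mathbb Z)$. For $y\in V(\mathbb Q)$, let $\hat\phi(y)$ be the mean value of $\phi(x)e([x,y])$. Put
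$$\xi_i(\phi,s)=\sum_{x\in G(\mathbb Z)\backslash V^{(i)}}\frac{\phi(x)}{|\mathrm{Stab}(x)|\,|\Delta(x)|^{s}}\qquad(\Re s>1),$$
and define $\xi_j(\hat\phi,s)$ in the same way. There is a fixed real polynomial $\Pi_0$, with zeros among $1,\,1\pm\frac16,\,1\pm\frac14$, such that $\Pi_0(s)\xi_i(\phi,s)$ is entire and has polynomial growth in vertical strips. Moreover,
$$\xi_i(\phi,1-s)=\sum_j\gamma_{ij}(s)\,\xi_j(\hat\phi,s).$$
Here $\gamma_{ij}(s)$ is independent of $\phi$. It is the product of $c^s\,\Gamma(s)^4\prod_\pm\Gamma(s\pm\frac16)^2\Gamma(s\pm\frac14)^2$, where $c>0$, and a linear combination of the functions $e^{\pi iks/2}$ with $|k|\le12$.

**(Q4) Counts.** The following counts are by absolute discriminant up to $X$.

- There are $O(X^{1+\epsilon})$ quartic étale algebras ([B2], together with the counts for smaller groups).
- There are $O(X^{4/5})$ $A_4$-quartic fields [BSTTTZ, Theorem 1.4].
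- There are $O(X^{1/2+\epsilon})$ Galois cubic or quartic fields (classical; see [Ba] for the quartic case).
- The number of cubic fields with finitely many local conditions has the form $cX+c'X^{5/6}+O(X^{2/3+\epsilon})$ [BTT, Theorem 1.3].

## 3. A lattice point estimate

### 3.1. The third derivative of the discriminant

**Lemma 3.** *Let $x\in V(\mathbb C)$ be nonsingular. The hypersurface $\Delta=\Delta(x)$ has nondegenerate second fundamental form at $x$. If $\mathcal C$ is the cubic term in the Taylor expansion of $\Delta^{1/12}$ at $x$, then the cone $\{\nabla\mathcal C=0\}\subset\mathbb C^{12}$ has dimension at most 5.*

*Proof.* The nonsingular points form one orbit, so it suffices to treat one point. View $x$ as a symmetric matrix of linear forms in $u,v$. Let $\omega=e(1/3)$, let $(i,j,k)=(i,i+1,i+2)$ modulo 3, and put $l_i=\omega^iu+\omega^{-i}v$. Take $x_0=\mathrm{diag}(l_1,l_2,l_3)$, which has determinant $u^3+v^3$.

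Write the diagonal entries and the $(j,k)$ entries of a general point as
$$l_i'=(1+\lambda+s_i)l_i+El_i,\qquad n_i=z_i\omega^iu+z_i'\omega^{-i}v,$$
where $\sum s_i=0$, $Eu=\tau u+\alpha v$ and $Ev=\beta u-\tau v$. Replace $\alpha,\beta$ by $y_i=\beta\omega^i+\alpha\omega^{-i}$, so that $\sum y_i=0$. Then $(\lambda,s,y,\tau,z,z')$ are affine coordinates centred at $x_0$. The determinant of the matrix is
$$l_1'l_2'l_3'-\sum l_i'n_i^2+2n_1n_2n_3 .$$

First let $\lambda=0$. Put $c_i=(El_j\wedge l_k)/(l_j\wedge l_k)$. Then $c_k-c_j=y_i$, $\det E=-\tau^2-\frac16\sum y_i^2$, and
$$\frac{l_j'\wedge l_k'}{l_j\wedge l_k}=(1+s_j)(1+s_k)+(s_k-s_j)c_i+\det E.$$
When all $n_i$ vanish, $\frac12\log(\Delta/\Delta(x_0))$ is the sum of the logarithms of these three quantities.

The differential of $\frac12\log\mathrm{disc}$ at $u^3+v^3$ sends a binary cubic to the sum of its $u^3$ and $v^3$ coefficients. So when $s=E=0$, the $n_i$ contribute
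$$-\sum(z_i^2+z_i'^2)+2z_1z_2z_3+2z_1'z_2'z_3'$$
up to third order. To find the terms that are quadratic in $n$ and linear in $(s,E)$, move the diagonal back to $x_0$, to first order, using $(1-E,\mathrm{diag}(1-s_i/2))$. This replaces $n_i$ by $(1+s_i/2-E)n_i$, that is,
$$z_i\mapsto(1+\tfrac{s_i}2-\tau)z_i-\beta\omega^iz_i',\qquad z_i'\mapsto(1+\tfrac{s_i}2+\tau)z_i'-\alpha\omega^{-i}z_i.$$
Collecting terms, we find $\frac12\log(\Delta/\Delta(x_0))=-\mathcal Q+\mathcal C_0$ up to third order, where
$$\mathcal Q=3\tau^2+\sum\big(s_i^2+s_iy_i+\tfrac12y_i^2+z_i^2+z_i'^2\big),$$
$$\mathcal C_0=\sum\big(\tfrac23s_i^3+y_i(s_i^2+2z_iz_i')-(s_i-2\tau)z_i^2-(s_i+2\tau)z_i'^2\big)+2z_1z_2z_3+2z_1'z_2'z_3'.$$
The form $\mathcal Q$ is nondegenerate on the tangent hyperplane $\lambda=0$. This proves the first claim. By homogeneity, $\mathcal C$ is a nonzero multiple of $\mathcal C_0+\lambda\mathcal Q$.

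Consider the subspace $y=z'=0$, which has codimension 5. On it, $\nabla\mathcal C=0$ implies that $s_i^2+\lambda s_i$ and $2s_i^2+2\lambda s_i-z_i^2$ are independent of $i$. Hence $z_i^2=\zeta$ is independent of $i$. The derivatives in $z_i$, $\tau$ and $\lambda$ give
$$(s_i-2\tau-\lambda)z_i=z_jz_k,\qquad\zeta=-\lambda\tau,\qquad3\tau^2+3\zeta+\sum s_i^2=0.$$

- Suppose $\zeta\ne0$. Then $(s_i-2\tau-\lambda)\zeta=z_1z_2z_3$, so $s=0$ and $(2\tau+\lambda)^2=\zeta=-\tau^2=-\lambda\tau$. This forces $\lambda=\tau$ and then $\tau=0$, a contradiction.
- Suppose $\zeta=\lambda=0$. The $s_i^2$ are equal and $\sum s_i=0$, so $s=0$. Then $\tau=0$.
- Suppose $\zeta=\tau=0$. Then $\sum s_i^2=0$, so $s_i^2+\lambda s_i=0$ for each $i$. Since $\sum s_i=0$, we get $s=0$.

So the projective critical locus meets this subspace only in the point given by the $\lambda$-axis. That point is isolated in the critical locus, because $\mathcal Q$ is nondegenerate. Every other component therefore misses a linear subspace of codimension 5, and has projective dimension at most 4. ∎

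### 3.2. A volume bound

The next lemma is a version of the argument of [D] and [RM].

**Lemma 4.** *Let $\mathcal C$ range over a compact set of symmetric trilinear forms on $\mathbb R^{12}$, each satisfying $\dim_{\mathbb C}\{y:\mathcal C(\cdot,y,y)=0\}\le5$. Let $\sigma_1(v)\ge\sigma_2(v)\ge\cdots$ be the singular values of $\mathcal C(v,\cdot,\cdot)$. Then for $0<\kappa\le1$,*
$$\int_{|v|\le2}\ \prod_{i=1}^7\frac{\kappa}{\kappa+\sigma_i(v)}\,dv\ll\kappa^7\log^7(2/\kappa).$$

*Proof.* By dyadic decomposition, it suffices to show that the set of $|v|\le 2$ with $\sigma_i(v)\le E_i$ for all $i\le7$ has volume $O(E_1\cdots E_7)$.

Put $M=\mathcal C(v,\cdot,\cdot)$. From a fixed finite set of orthonormal bases, choose one, $(e_j)$, that is close to an eigenbasis of $M$ ordered by decreasing absolute eigenvalue. By the Cauchy–Binet formula, the leading $b\times b$ minor of $M$ has size $\asymp\sigma_1\cdots\sigma_b$, and every $b\times b$ minor is $O(\sigma_1\cdots\sigma_b)$.

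Let $0\le b\le\min(6,\operatorname{rank}M)$. For $j>b$, let $y_j\in e_j+\langle e_1,\dots,e_b\rangle$ be $M$-orthogonal to $e_1,\dots,e_b$. The $y_j$ are bounded, by Cramer's rule. The entries $M(y_i,y_j)$ of the Schur complement are rational functions of $v$ of bounded degree. They are $O(\sigma_{b+1})$. By the orthogonality, their differentials are $\mathcal C(\cdot,y_i,y_j)$.

Suppose these differentials span a space of dimension $d$. Then $\mathcal C(\cdot,y,y)=0$ imposes $d$ equations on the complex span of the $y_j$. Hence $12-b-d\le5$, that is, $d\ge7-b$. In particular, the Schur complement does not vanish identically near $v$. So $M$ has generic rank at least 7, and we may assume $\sigma_7(v)>0$.

The bound $d\ge7-b$ holds for arbitrary $y_j\in e_j+\langle e_1,\dots,e_b\rangle$. By compactness, given any $(6-b)$-dimensional space of linear forms, one of the differentials lies at distance $\gg1$ from it. We can therefore choose entries $f_6,f_5,\dots,f_0$ in turn, one for each $b$, and then five coordinates, so that the resulting map to $\mathbb R^{12}$ has Jacobian $\gg1$ at $v$.

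There are $O(1)$ possible maps. By Bézout's theorem, each is $O(1)$-to-one where its Jacobian is nonzero. Since $f_b\ll E_{b+1}$, a change of variables gives the volume bound. ∎

### 3.3. An exponential sum

**Lemma 5.** *Let $\Phi=c|\Delta|^{1/12}$ with $|c|\asymp1$. Let $a$ lie in a bounded subset of $C_c^\infty(V(\mathbb R)\setminus\{\Delta=0\})$. For every lattice $\Gamma$, every $\alpha\in V(\mathbb R)$, and $1\le H\le S^{1/2}$,*
$$\mathcal A:=\det\Gamma\sum_{y\in\Gamma+\alpha}a(y)e(S\Phi(y))\ll S^\epsilon\max(1,HS^{-1/3})^{-7/2}\,n_{\Gamma^*}(H).$$

*Proof.* By (2.1) we have $\mathcal A\ll n_{\Gamma^*}(1)$. So we may assume that $S$ is large and $H\ge S^{1/3}$. Put
$$\delta=S^{-1/3},\qquad\kappa=(H\delta)^{-1},\qquad D=\det\Gamma,\qquad\mathfrak n=n_{\Gamma^*}(H).$$
Fix a smooth function $\vartheta$ of integral 1 supported in $|y|\le\frac12$. Insert $1=\delta^{-12}\int\vartheta((y-z)/\delta)\,dz$ in the sum, and apply Cauchy–Schwarz in $z$. This gives
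$$|\mathcal A|^2\ll D\delta^{-12}\sum_{h\in\Gamma,\ |h|\le\delta}|\mathcal A_h|,\qquad\mathcal A_h=D\sum_ya(y+h)\overline{a(y)}\,e\big(S\Phi(y+h)-S\Phi(y)\big).$$

Insert the same partition of unity in $\mathcal A_h$. For $|y-z|\le\delta$, the phase equals a constant, plus $S\Phi''(z)(h,y-z)$, plus a function whose $j$th derivatives are $O(\delta^{-j})$. This holds because $S\delta^3=1$. Poisson summation now gives, for any fixed $J$,
$$\mathcal A_h\ll\int\sum_{x\in\Gamma^*}\big(1+\delta|x-S\Phi''(z)h|\big)^{-J}dz,$$
where $z$ runs over a fixed compact set of nonsingular points.

Replace $z$ by $z+H\delta^2u$ and average over $|u|\le1$. Write $h=\delta v$ and $\mathcal C_z=\Phi'''(z)$. Since $H^2\le S$,
$$S\Phi''(z+H\delta^2u)h=S\Phi''(z)h+H\,\mathcal C_z(v,u,\cdot)+O(1/\delta).$$
Put $x'=(x-S\Phi''(z)h)/H$. Diagonalizing $\mathcal C_z(v,\cdot,\cdot)$ shows that, for large $J$,
$$\int_{|u|\le1}\big(1+\kappa^{-1}|x'-\mathcal C_z(v,u,\cdot)|\big)^{-J}du\ll(1+|x'|)^{-J/2}\,\Theta_z(v),\qquad\Theta_z(v)=\prod_{i\le7}\frac\kappa{\kappa+\sigma_i(v)}.$$
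Summing over $x$ gives $\mathcal A_h\ll\mathfrak n\int\Theta_z(h/\delta)\,dz$.

The function $\Theta_z(h/\delta)$ varies by a bounded factor as $h$ runs over a ball of radius $\kappa\delta=1/H$. By (2.1), such a ball contains $O(\mathfrak n/(DH^{12}))$ points of $\Gamma$. Hence
$$|\mathcal A|^2\ll\mathfrak n^2\int\!\!\int_{|v|\le2}\Theta_z(v)\,dv\,dz\ll\mathfrak n^2\kappa^7S^\epsilon,$$
by Lemmas 3 and 4. ∎

### 3.4. Lattice points in thin shells

Fix a smooth function $w\ge0$ on $V(\mathbb R)\setminus\{0\}$. We take it homogeneous of degree 0 and supported in a sufficiently small closed cone around a nonsingular point.

**Proposition 6.** *Let $F$ lie in a bounded subset of $C_c^\infty(\mathbb R)$. Let $T\ge1$ and $T^{-1}\le r\le T^{-1/2}$. Uniformly for all lattices $\Lambda$ and all $\alpha\in V(\mathbb R)$,*
$$\sum_{x\in\Lambda}e([\alpha,x])\,w(x)F(T\log|\Delta(x)|)\ll T^\epsilon\Big(T^{11/2}\max(1,rT^{2/3})^{-7/2}\,n_\Lambda(r)+\frac{n_\Lambda(1)}T\Big).$$
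*If $\int F(u)u^jdu=0$ for $0\le j\le5$, the last term may be omitted.*

*Proof.* Write $x=e^{u/12}y$ with $|\Delta(y)|=1$. The Fourier transform of $w(x)F(T\log|\Delta(x)|)$ is then
$$\int F(Tu)\,e^u\,\hat{\mathfrak m}(e^{u/12}\xi)\,du,$$
where $\mathfrak m$ is a smooth measure on a small piece of the hypersurface $|\Delta|=1$.

By Lemma 3, this hypersurface has nonzero Gaussian curvature. By stationary phase [So, §1.2], $\hat{\mathfrak m}(\xi)$ is the sum of a Schwartz function and two terms $a_\pm(\xi)e(\Phi_\pm(\xi))$. The $a_\pm$ are symbols of order $-11/2$, supported in small cones around the two normal directions. The phases $\Phi_\pm(\xi)$ are critical values of $-[\,\cdot\,,\xi]$ on the hypersurface.

The Gauss map is equivariant and is a local diffeomorphism. So the normal vectors have open orbits and are nonsingular. The phases are nonzero, homogeneous of degree 1, and locally invariant under $\mathrm{SL}_2\times\mathrm{SL}_3$. Hence they are constant multiples of $|\Delta(\xi)|^{1/12}$.

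Apply Poisson summation, and split the dual sum smoothly into dyadic ranges $1+|\xi|\asymp S$. The Fourier transform is $O((T/|\xi|)^J)$ for every $J$, so the ranges $S>T^{1+\epsilon}$ contribute $O(n_\Lambda(r))$ by (2.1). Each remaining range contributes an integral $\int F(Tu)D_S(u)\,du$. Lemma 5, with $\Gamma=S^{-1}\Lambda^*$ and $H=r_SS$, gives
$$D_S^{(j)}(u)\ll S^{j+13/2+\epsilon}\max(1,r_SS^{2/3})^{-7/2}\,n_\Lambda(r_S)\qquad(S^{-1}\le r_S\le S^{-1/2}).\tag{3.1}$$
The integral is $\ll T^{-1-j}\sup|D_S^{(j)}|$. Here we may take $j=0$ in general, and $j=6$ if the moments of $F$ vanish.

For $1/r\le S\le T$, take $r_S=r$. The right side of (3.1) increases with $S$, and its value at $S=T$ gives the first term of the proposition. For $T<S\le T^{1+\epsilon}$, take $r_S=\min(r,S^{-1/2})$. This costs a factor $T^{O(\epsilon)}$.

For $S\le1/r$, take $r_S=1/S$. By (2.1), $S^{j+13/2}n_\Lambda(1/S)$ is comparable to a log-convex function of $\log S$, and this function is increasing if $j=6$. So it is dominated by its values at $S=1$ and $S=1/r$, and by the latter alone if $j=6$. ∎

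## 4. The maximality sieve

Enlarge $\mathcal S$ so that it contains $\infty$ and all primes below a large absolute constant. We may assume that $\Sigma_\infty$ is a single algebra, corresponding to $V^{(i)}$. In this section $p\notin\mathcal S$. From now on, $q$ and $m$ are coprime squarefree integers with no prime factor in $\mathcal S$.

Let $\mathcal L_p$ be the set of translates of $L_1$, viewed as sublattices of $V(\mathbb Z)$. It is indexed by $(\mathbb P^1\times\mathbb P^2)(\mathbb F_p)$, that is, by a member of the pencil and a point of the plane. Put
$$\nu_p=\sum_{L\in\mathcal L_p}1_L,\qquad\rho_p=\nu_p-1_{\rm nm}.$$
Extend $\nu_q$ and $\rho_m$ multiplicatively, and define $\mathcal L_q$ by taking intersections. Thus $\#\mathcal L_q\ll q^{3+\epsilon}$.

Let $\phi_{\mathcal S}$ be the periodic function that imposes maximality and the condition $\Sigma_p$ at the primes of $\mathcal S$. On nonsingular $x$, the indicator function of the maximal orders satisfying these conditions is
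$$\phi_{\max}=\phi_{\mathcal S}\prod_p(1-\nu_p+\rho_p)=\sum_{q,m}\mu(q)\phi_{q,m},\qquad\phi_{q,m}=\phi_{\mathcal S}\,\nu_q\,\rho_m.\tag{4.1}$$
The Fourier coefficients of the indicator function of a sublattice have $\ell^1$-norm 1. So (Q2) gives:
$$\phi_{\mathcal S}\rho_m\text{ is a combination of additive characters with coefficients of }\ell^1\text{-norm }O(m^{5+\epsilon}).\tag{4.2}$$

For a given $K$, let $\alpha_k$ be the number of cosets $g\in G(\mathbb Z_p)\backslash G(\mathbb Q_p)$ such that $gx_K$ is integral of index $p^k$. Thus $\alpha_0=1$, and $\alpha_k=0$ for $k<0$.

**Lemma 7.**

1. *There is an absolute constant $C$ such that $\alpha_k\le C^kp^{k-1}$ for $k\ge1$.*
2. *If $x$ has index $p^k$ at $p$, then $\nu_p(x)\le\alpha_{k-1}$. If $k\le1$, then $\rho_p(x)=0$.*
3. *There is a multiset $\mathcal M_p$ of $O(p^6)$ sublattices containing $p^2V(\mathbb Z)$ such that*
$$|\rho_p|\le\sum_{L\in\mathcal M_p}1_L,\qquad\sum_{L\in\mathcal M_p}[V(\mathbb Z):L]^{-1}\ll p^{-4}.$$

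*Proof.* (1) Let $o_k$ be the number of $\mathbb Z_p$-orders of index $p^k$. Every nonmaximal order is a maximal subring of some order $\mathcal O$, and it contains $p\mathcal O$ by Nakayama's lemma.

Let $J$ be the radical of $\mathcal O/p\mathcal O$. There are $O(1)$ maximal subalgebras containing $J$. Every other maximal subalgebra contains $J^2$ and the separable part, and corresponds to a maximal submodule of $J/J^2$. The number of such submodules is $O(1)$ if $\mathcal O$ is maximal, and $O(p)$ if $\dim J/J^2\le2$.

If $\dim J/J^2=3$, then $\mathcal O=\mathbb Z_p+p\mathcal O'$ for an order $\mathcal O'$. In this case there are $O(p^2)$ maximal subrings, all of index $p$. Hence
$$o_1\ll1,\qquad o_k\ll p(o_{k-1}+o_{k-2}+o_{k-3})+p^2o_{k-4}.$$
By induction, $o_k\le C^kp^{k-1}$ for $k\ge1$. By (Q1), $\alpha_k=\sum_jp^jo_{k-3j}$, and the claim follows.

(2) Let $\gamma$ act by $(A,B)\mapsto(A,pB)(u_1/p,u_2,u_3)$. It divides $\Delta$ by $p^2$, and $L_1=V(\mathbb Z_p)\cap\gamma^{-1}V(\mathbb Z_p)$. So distinct translates of $L_1$ containing $x$ give distinct cosets counted by $\alpha_{k-1}$.

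On $L_0$, $L_2$ and $L_3$ respectively, the pairs
$$(A/p,B),\qquad(A/p,B/p)(u_1,u_2,pu_3),\qquad(A/p^2,B)(u_1,u_2,pu_3)$$
are integral, with discriminants $\Delta/p^6$, $\Delta/p^4$ and $\Delta/p^4$. So an element of index $p$ lies in no translate of these three lattices. By (Q2) it has $\nu_p\ge1$, and hence $\nu_p=1$.

(3) If $\nu_p\ge1$, then $|\rho_p|=\nu_p-1\le\binom{\nu_p}2$. If $\nu_p=0$, then $|\rho_p|=1_{\rm nm}$. So we may take $\mathcal M_p$ to consist of the pairwise intersections of members of $\mathcal L_p$, together with the translates of $L_0,L_2,L_3$. Their numbers and indices are as follows.

| Lattices | Number | Index |
|---|---|---|
| intersections: different members, different points | $O(p^6)$ | $p^{10}$ |
| intersections: same member | $O(p^5)$ | $p^9$ |
| intersections: same point | $O(p^4)$ | $p^8$ |
| translates of $L_3$ | $O(p^4)$ | $p^8$ |
| translates of $L_0$ and $L_2$ | $O(p^2)$ | $p^6$ |

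Here a translate of $L_3$ is determined by a line modulo $p$ and a member of the pencil modulo $p^2$. ∎

Define $\mathcal M_m$ by taking intersections. The next lemma shows that, on average, the lattices in $\mathcal L_q$ and their duals have few short vectors.

**Lemma 8.**

1. $\sum_{L\in\mathcal L_q}n_L(q^{2/9})\ll q^{3+\epsilon}$.
2. $\sum_{L\in\mathcal L_q}n_{L^*}(q^{-5/4})\ll q^{3+\epsilon}$.
3. *For $0\ne x\in V(\mathbb Z)$, we have $\sum_{q\le Q}\nu_q(x)\ll Q^{3+\epsilon}|x|^\epsilon$.*

*Proof.* Let $Y_1\subset V$ be the union of the types (D), (C) and (B). It has dimension 8. Let $Y_2\subset Y_1$ be the variety of pairs $(c_1l^2,c_2l^2)$ with $l$ linear. It has dimension 4. By Noether normalization, for $Y\in\{Y_1,Y_2\}$, $d\mid q$ and $P\ge1$,
$$\#\{|x|\le P:\ x\bmod p\in Y\text{ for all }p\mid d\}\ll d^\epsilon P^{\dim Y}(1+P/d)^{12-\dim Y}.\tag{4.3}$$

If $x\in L\in\mathcal L_p$, then modulo $p$ the point attached to $L$ is a common zero of the pencil, and the member attached to $L$ is singular there. If two members are singular at one point, then all members are. Therefore $\nu_p(x)$ is $O(1)$ when $x\bmod p\notin Y_1$, is $O(p)$ when $x\bmod p\notin Y_2$, and is $O(p^2)$ when $p\nmid x$. In particular $\nu_q(x)\ll q^{2+\epsilon}\gcd(q,x)$, which gives (3).

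For (1), let $x$ be primitive. Let $d_j$ be the product of the primes $p\mid q$ with $x\bmod p\in Y_j$. Then $d_2\mid d_1$, and $\nu_q(cx)\ll q^\epsilon c^3d_1d_2$ for every positive integer $c$. Apply (4.3) in the three cases $d_1\le P$, $d_2\le P<d_1$ and $P<d_2$. This gives
$$\sum_{|x|\le P,\ x\text{ primitive}}d_1d_2\ll q^\epsilon(P^{12}+qP^9+q^2P^4).$$
Take $P=q^{2/9}/c$, multiply by $c^3$, and sum over $c\ll q^{2/9}$. The result is $O(q^{3+\epsilon})$, as is the contribution of $x=0$.

For (2), let $\xi\in L^*$. For $p\mid q$, the vector $p^2\xi$ is $p$-integral and reduces into $Y_2$. If its reduction is nonzero, that reduction determines $L$ at $p$. Let $d$ be the product of the primes at which it is nonzero. Then $qd\xi$ is integral and has length at most $dq^{-1/4}\le d^{3/4}$. By (4.3) there are $O(d^{3+\epsilon})$ such $\xi$. Each lies in $O(q^\epsilon(q/d)^3)$ of the lattices $L^*$. Summing over $d\mid q$ gives (2). ∎

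## 5. Reduction to oscillating test functions

Put $\theta=59/71$ and $N=X^{1/852}$, and define
$$R=X^{1/12}=N^{71},\qquad T_*=N^{144},\qquad T_0=N^{88},\qquad Z_0=N^{73}.$$
Thus $X^\theta=X/T_*=N^{708}$.

Let $\Pi(s)=s^6(s-1)^2(s-\frac56)\Pi_0(s)$, and write $\tilde f(s)=\int f(u)e^{su}du$. A *$T$-wave* is a function $f(u)=F(Tu)$, with $F$ in a fixed bounded subset of $C_c^\infty(\mathbb R)$, such that $\tilde f/\Pi$ is entire. In particular, the first six moments of $F$ vanish. Write $f_X(D)=f(\log(|D|/X))$.

To bound the tail of the sieve we need a count in short intervals, and we obtain it by iteration. Let $\mathrm H(\beta)$ be the statement that, for all $X,T\ge1$,
$$\#\{K\text{ quartic étale}:\ |\log(|D_K|/X)|\le1/T\}\ll X^\epsilon(X/T+X^\beta).$$
By (Q4), $\mathrm H(1)$ holds.

**Proposition 9.** *Assume $\mathrm H(\beta)$ with $\theta\le\beta\le1$, and let $0<\eta<1/10$. Put $\beta'=\max(\theta+6\eta,\ \beta-\eta/10)$. For $1\le T\le T_*$ and every $T$-wave $f$,*
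$$\sum_{K\in\mathcal F}f_X(D_K)\ll X^{\beta'+\epsilon}.$$

This is proved in §§6–7. We first treat the algebras that are not $S_4$-fields, and the tail of the sieve. Let $\mathcal E$ be the set of all quartic étale algebras satisfying $\Sigma$.

**Lemma 10.** *For $T\le T_*$ and every $T$-wave $f$,*
$$\sum_{K\in\mathcal E\setminus\mathcal F}\frac{f_X(D_K)}{|\mathrm{Aut}\,K|}\ll X^{4/5}.$$
*Also, a quadratic field of discriminant $d$ lies in $O(X^{1+\epsilon}d^{-2})$ quartic fields with $|D_K|\le X$.*

*Proof.* Apart from $O(X^{4/5})$ algebras, $\mathcal E\setminus\mathcal F$ consists of three families, on each of which $|\mathrm{Aut}\,K|$ is constant. These are the algebras $\mathbb Q\times K_3$ with $K_3$ a non-Galois cubic field, the $D_4$-fields, and the products of two nonisomorphic quadratic étale algebras. The first family is handled by (Q4) and partial summation, since $\tilde f(1)=\tilde f(5/6)=0$.

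For the other two, let $k$ be $\mathbb Q$ or a quadratic field, of discriminant $d$. Consider the Dirichlet series that counts quadratic étale extensions of $k$ by the norm of the relative discriminant, with prescribed completions above $\mathcal S$. By class field theory (compare [CDO]), it is a linear combination of the functions
$$\prod_{\mathfrak p\nmid\mathcal S}\big(1+\chi_\alpha(\mathfrak p)\mathrm N\mathfrak p^{-s}\big)=L^{\mathcal S}(s,\chi_\alpha)/\zeta_k^{\mathcal S}(2s),$$
with coefficients that are entire and bounded for $\Re s\geq0$. Here $\alpha\in k^\times/k^{\times2}$ has even valuation outside $\mathcal S$, and $\chi_\alpha$ is the character of $k(\sqrt\alpha)$. By genus theory there are $O(|d|^\epsilon)$ such $\alpha$. Taking $s=1+\epsilon$ proves the second claim.

For $\Re s\ge2/3$, away from $s=1$, the convexity bound shows that these functions are $O((|d||s|^2)^{1/6+\epsilon})$. Multiply by $|d|^{-2s}$ and sum over quadratic $k$; the sum converges. For the third family, take products of two series over $\mathbb Q$.

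Up to $O(X^{1/2+\epsilon})$ terms, each family is thus counted by a series that continues to $\Re s\ge2/3$ with growth $O(|s|^{1/3+\epsilon})$. Its only pole is at $s=1$, of order at most 2, and $\tilde f$ cancels it. Shifting the contour gives $O(X^{2/3}T^{1/3+\epsilon})=O(X^{3/4})$. ∎

Now fix $T$ and $f$ as in Proposition 9, and put
$$U=X^\eta T_*/T.$$

**Lemma 11.** *Assume $\mathrm H(\beta)$. Then*
$$\sum_{x\in G(\mathbb Z)\backslash V(\mathbb Z)}\ \sum_{qm^2>U}|\phi_{q,m}(x)f_X(\Delta(x))|\ll X^{\beta'+\epsilon}.$$

*Proof.* Let $x$ have index $n$, which we may take prime to $\mathcal S$. Put $n^*=\prod p^{\min(2,v_p(n))}$. By Lemma 7(2), $\phi_{q,m}(x)\ne0$ forces $qm^2\mid n^*$. Also
$$\sum_{q,m}|\phi_{q,m}(x)|\le\prod_{p\mid n}(2+2\nu_p(x)).$$
So, for given $K$ and $n$, the total weight of the orbits is at most $b(n)$, where $b$ is multiplicative and independent of $K$. Since $\nu_p\le\min(\alpha_{k-1},2p^3)$, Lemma 7 lets us take
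$$b(p)=C,\qquad b(p^k)=C^kp^{\min(2k-3,\,k+2)}\quad(k\ge2),$$
for some absolute constant $C$. By $\mathrm H(\beta)$, the sum in the lemma is
$$\ll X^\epsilon\sum_{n^*>U}b(n)\Big(\frac X{Tn^2}+\frac{X^\beta}{n^{2\beta}}\Big).$$
The Euler product $\sum b(n)n^{-2s}(n^*)^c$ converges for $(s,c)=(1,1-\epsilon)$ and for $(s,c)=(\theta,1/10)$. In the second case the largest term is the one with $k=5$, and $7-10\theta+\frac15<-1$. So the sum is $\ll X^\epsilon\big(X/(TU)+X^\beta U^{-1/10}\big)$. This suffices because $TU\ge T_*$ and $U\ge X^\eta$. ∎

### Proof of Theorem 1, assuming Proposition 9

Fix a real function $k\in C_c^\infty([-1,1])$ of integral 1. For $T$ at least a large constant $T_{\min}$, let $p_T(z)$ be the Hermite interpolation polynomial of $1/\tilde k(z)$ at the zeros of $z\Pi(Tz)$. It tends to a Taylor polynomial as $T\to\infty$, so its coefficients are bounded. Put
$$k_T(u)=T\cdot\big(p_T(-\tfrac d{du})k\big)(Tu).$$
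Then $k_T$ is supported in $[-1/T,1/T]$, and $\tilde k_T(s)-1$ is divisible by $s\Pi(s)$. Below, $T$ and $T'$ run over $T_{\min},2T_{\min},4T_{\min},\dots$

*Short intervals.* Let $F_+\ge0$ be a fixed bump function equal to 1 on $[-1,1]$. Put $h(u)=F_+(T'u)$ with $T'\le T_*$. Then
$$h=(h-h*k_{T'})+\sum_{T<T'}h*(k_{2T}-k_T)+h*k_{T_{\min}}.$$
The first term is a $T'$-wave. Each term of the sum is $T/T'$ times a $T$-wave. The last term is $O(1/T')$ and has bounded support.

Apply Proposition 9, Lemma 10 and (Q4) to each signature, with no other local restriction. This shows that $\mathrm H(\beta)$ implies $\mathrm H(\beta')$; the range $T'>T_*$ follows by monotonicity. The choice $\eta=(\beta-\theta)/7$ gives $\beta'-\theta=\frac{69}{70}(\beta-\theta)$. Iterating from $\beta=1$ proves $\mathrm H(\theta)$. So Proposition 9 holds unconditionally, with the bound $X^{\theta+\epsilon}$.

*The sharp cutoff.* Let $\iota$ be the indicator function of $(-\log2,0]$. Take $T'\asymp T_*$ with $T'\le T_*/2$, and write
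$$\iota=(\iota-\iota*k_{T'})+\sum_{T<T'}\iota*(k_{2T}-k_T)+\iota*k_{T_{\min}}.$$
The first term is bounded and is supported on two intervals of length $2/T'$. By $\mathrm H(\theta)$, it contributes $O(X^{\theta+\epsilon})$. Each term of the sum is a difference of two translates of a $T$-wave, so it also contributes $O(X^{\theta+\epsilon})$.

The last term is a fixed smooth function, and its transform agrees with $\tilde\iota$ at $1$ and at $5/6$. Apply (1.1) to it, noting that $13/16<\theta$. We obtain
$$\mathcal N_\Sigma(X)-\mathcal N_\Sigma(X/2)=\tfrac12C_1(\Sigma)X+\tfrac65(1-2^{-5/6})C_{5/6}(\Sigma)X^{5/6}+O(X^{\theta+\epsilon}).$$
Summing dyadically proves Theorem 1. ∎

## 6. Proposition 9 for $T\le T_0$

By (4.1) and Lemmas 10 and 11, it suffices to bound the sum over $qm^2\le U$ of the absolute values of
$$\frac1{2\pi i}\int_{(2)}\xi_i(\phi_{q,m},s)\tilde f(s)X^s\,ds.\tag{6.1}$$
The integrand is entire. Move the contour to $\Re s=-\epsilon$ and apply (Q3). By Stirling's formula, as $t\to\pm\infty$,
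$$\gamma_{ij}(1+\epsilon+it)=|t|^{6+12\epsilon}e^{i(12t\log|t|+c't)}\big(c_\pm+O(1/|t|)\big).$$
We have $\tilde f(s)=T^{-1}\tilde F(s/T)$, and $\tilde F$ and its derivatives decay rapidly on vertical lines. Expand the dual Dirichlet series. For each term, apply the second derivative test on dyadic ranges of $t$; the phase has second derivative $12/t$. This shows that (6.1) is
$$\ll T^{11/2+12\epsilon}\sum_j\xi_j(|\hat\phi_{q,m}|,1+\epsilon).\tag{6.2}$$

Write $|\hat\phi_{q,m}|=\prod_p\psi_p$, where each $\psi_p$ is a compactly supported $G(\mathbb Z_p)$-invariant function on $V(\mathbb Q_p)$. Since $G$ has class number one,
$$\sum_j\xi_j(|\hat\phi_{q,m}|,s)=\sum_K\frac{|D_K|^{-s}}{|\mathrm{Aut}\,K|}\prod_pZ_p(s),\qquad Z_p(s)=\sum_{g\in G(\mathbb Z_p)\backslash G(\mathbb Q_p)}\psi_p(gx_K)|\chi(g)|_p^s,$$
where $K$ runs over all quartic étale algebras.

The map $g\mapsto gy$ has degree at most 24, and its Jacobian at the identity is a fixed rational multiple of $\Delta(y)$. Hence $G(\mathbb Z_p)y$ has volume $\asymp|\Delta(y)|_p$, and
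$$Z_p(1+\epsilon)\ll p^{O(\epsilon)}\,|D_K|_p^{-1}\int_{G(\mathbb Q_p)x_K}\psi_p(y)\,dy.\tag{6.3}$$
For $p\in\mathcal S$ this is $O(1)$. For $p\notin\mathcal S$ we have $v_p(D_K)\le3$, and there are three cases.

**The case $p\nmid qm$.** By Lemma 7(1), $Z_p(1+\epsilon)\le\sum_k\alpha_kp^{-2k}=1+O(p^{-2})$.

**The case $p\mid m$.** By (Q2), the integral in (6.3) is $O(p^5)$. Hence $Z_p(1+\epsilon)\ll p^{7+O(\epsilon)}\gcd(p,D_K)$.

**The case $p\mid q$.** The integral equals $\#\mathcal L_p$ times the probability $\pi_K$ that a random element of $L_1^*$ has algebra $K\otimes\mathbb Q_p$. The substitution $u_1\mapsto pu_1$ carries $L_1^*$ to
$$\{x\in V(\mathbb Z_p):\ p\mid b_{11},b_{12},b_{13}\}.$$
On this lattice,
$$\det(uA+vB)\equiv(\det A)u^3+c_1u^2v+c_2uv^2\pmod p,$$
where $c_1=\operatorname{tr}(\operatorname{adj}(A)B)$ and $c_2=a_{11}(b_{22}b_{33}-b_{23}^2/4)$. These are coprime polynomials in the nine remaining coordinates. Also $\Delta$ does not vanish identically modulo $p$ on the lattice. So $\pi_K\ll1/p$ if $p\mid D_K$.

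If $v_p(D_K)=3$, then $p$ is totally ramified, so the four common zeros of $A$ and $B$ have the same reduction. The pair modulo $p$ then has type (D), (C), (B) or $(1^4)$. By the table of orbits in [TT2, §7.1], its resolvent is zero or has a triple root. Hence $c_1\equiv c_2\equiv0$, and $\pi_K\ll p^{-2}$.

Thus, for every $K$, we have $Z_p(1+\epsilon)\ll p^{3+O(\epsilon)}\gcd(p,D_K)$ when $p\mid q$.

Since $\sum_{q\le Q}\gcd(q,D)\ll Q|D|^{\epsilon/4}$, these estimates and (Q4) give
$$\sum_{qm^2\le U}\sum_j\xi_j(|\hat\phi_{q,m}|,1+\epsilon)\ll U^{O(\epsilon)}\sum_K|D_K|^{-1-\epsilon}\sum_{qm^2\le U}q^3m^7\gcd(qm,D_K)\ll U^{4+O(\epsilon)}.$$
By (6.2), the total is
$$\ll X^\epsilon U^4T^{11/2}\le X^{4\eta+\epsilon}T_*^4T_0^{3/2}=X^{4\eta+\epsilon}N^{576+132}=X^{\theta+4\eta+\epsilon}.\qquad∎$$

## 7. Proposition 9 for $T_0\le T\le T_*$

### 7.1. Cutting off the cusp

Let $G^1=\{g\in G(\mathbb R):\chi(g)=1\}$. Choose $w$ as in §3.4, supported in $V^{(i)}$, and normalized so that $\int_{G^1}w(g^{-1}x)\,dg=1$ for $x\in V^{(i)}$.

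By reduction theory, $G(\mathbb Z)\backslash G^1$ has a fundamental domain $\mathcal D$ whose elements have the form $g=\mathbf a\omega$. Here $\omega$ lies in a fixed compact set, and
$$\mathbf a=\big(\mathrm{diag}(t^{-1},t),\ \mathrm{diag}(s_1^{-2}s_2^{-1},\,s_1s_2^{-1},\,s_1s_2^2)\big),\qquad t,s_1,s_2\ge1.$$
Put $Z=t^2s_1^6s_2^6$. The part of $\mathcal D$ on which $t,s_1,s_2$ lie in given dyadic ranges has measure $O(1/Z)$.

The element $\mathbf a$ multiplies $a_{11},a_{12},a_{13},a_{22},a_{23},a_{33}$ by the weights
$$t^{-1}\cdot\big(s_1^{-4}s_2^{-2},\ \ s_1^{-1}s_2^{-2},\ \ s_1^{-1}s_2,\ \ s_1^2s_2^{-2},\ \ s_1^2s_2,\ \ s_1^2s_2^4\big).$$
The weights of the $b_{ij}$ are the same with $t$ in place of $t^{-1}$. Denote the weight of a coordinate by $\mathrm{wt}$. The operator norms of $g$ and $g^{-1}$ on $V$ are $O(Z^{2/3})$.

For a $G(\mathbb Z)$-invariant function $\phi$, put
$$I(\phi)=\int_{g\in\mathcal D,\ Z\le Z_0}I_g(\phi)\,dg,\qquad I_g(\phi)=\sum_{x\in V(\mathbb Z)}\phi(x)\,w(g^{-1}x)f_X(\Delta(x)).$$
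Without the restriction $Z\le Z_0$, the integral would count each orbit in $V^{(i)}$ with weight $1/|\mathrm{Stab}(x)|$. With the restriction, each weight lies in $[0,1]$.

**Lemma 12.** $\sum_{K\in\mathcal F}f_X(D_K)=I(\phi_{\max})+O(X^{\theta+\epsilon})$.

*Proof.* We bound the contribution of $S_4$-fields from $Z>Z_0$, and then the contribution of other algebras from $Z\le Z_0$. If $x$ contributes to $I_g$, then $y=R^{-1}\mathbf a^{-1}x$ lies in a fixed compact set of nonsingular points.

*The $S_4$-fields with $Z>Z_0$.* The vector $\nabla\Delta(y)$ is nonsingular, as we saw in §3.4. It cannot be supported on coordinates of weight less than 1, because then the powers of $\mathbf a$ would contract it to 0. By compactness, some coordinate $x_j$ of weight at least 1 has $|\partial_j\Delta(y)|\gg1$.

With the other coordinates fixed, $x_j$ takes $O(1+R\,\mathrm{wt}(x_j)/T)$ values. Since $T\ge R$, this saves a factor $R$ over the number of lattice points in the box $\{|x_j|\ll R\,\mathrm{wt}(x_j)\text{ for all }j\}$.

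By (Q1), none of the tuples $(a_{11},b_{11})$, $(a_{11},a_{12},a_{13})$, $(a_{11},a_{12},a_{22})$ is zero. So $R\,\mathrm{wt}\gg1$ for all coordinates except possibly $a_{11}$ and $a_{12}$. The weights of $b_{11},a_{13},a_{22}$ have product $Z^{-1/2}$, so $Z\ll R^6$. Each of the $O(\log^3X)$ dyadic regions therefore contributes
$$\ll\frac{R^{11}}Z\max\Big(1,\frac1{R\,\mathrm{wt}(a_{11})}\Big)\max\Big(1,\frac1{R\,\mathrm{wt}(a_{12})}\Big).$$

- If both maxima equal 1, this is at most $R^{11}/Z_0=N^{708}$.
- If only the first exceeds 1, it equals $R^{10}t^{-1}s_1^{-2}s_2^{-4}\le R^{10}\,\mathrm{wt}(a_{11})^{1/2}\le R^{19/2}$.
- If both exceed 1, it equals $R^9s_1^{-1}s_2^{-2}\le R^9$.

*The other algebras with $Z\le Z_0$.* The parametrization identifies $\mathcal O_x/\mathbb Z$ with $\mathbb Z^3$ equivariantly. The scalar $R$ acts on $V$ as the element $(R^{-3},R^2)$ of $G(\mathbb R)$. The entries of the $\mathrm{GL}_3$-component of $\mathbf a$ are at least $Z^{-1/3}$. Since $y$ lies in a compact set, every element of $\mathcal O_x\setminus\mathbb Z$ has a conjugate of absolute value $\gg R^2Z_0^{-1/3}\ge R^{3/2}$.

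Here $\mathcal O_x=\mathcal O_K$. So for large $X$ the algebra $K$ has no nontrivial idempotent, and is a field. Any quadratic subfield has discriminant $|d|\gg R^3$. By Lemma 10, there are $O(X^{1+\epsilon}R^{-3})$ fields with such a subfield. The remaining fields are $A_4$-fields, which number $O(X^{4/5})$. ∎

By Lemmas 11 and 12, it remains to bound $\sum_{qm^2\le U}|I(\phi_{q,m})|$.

### 7.2. The main body

Write $\lesssim$ for an inequality that holds up to a factor $O(X^{6\eta+\epsilon})$. Fix $g$ with $Z\le Z_0$, and dyadic ranges $q\asymp Q$, $m\asymp M$ with $QM^2\le U$. It suffices to prove
$$\mathcal I:=Z^{-1}\sum_{q\asymp Q,\ m\asymp M}|I_g(\phi_{q,m})|\lesssim N^{708}.\tag{7.1}$$
We shall use the inequalities
$$QM^2T\le X^\eta T_*,\qquad QM^2\le X^\eta N^{56}.\tag{7.2}$$

**Short vectors.** For $L\in\mathcal L_q$ put $\Lambda_L=R^{-1}g^{-1}L$, and let
$$r_0=Q^{2/9}Z^{-2/3}R^{-1}.$$
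By Lemma 8(1),
$$\sum_{q\asymp Q}\sum_{L\in\mathcal L_q}n_{\Lambda_L}(r)\ll Q^{4+\epsilon}\qquad(r\le r_0).\tag{7.3}$$

For $P\le1$ we have
$$\prod_j\max(1,P\,\mathrm{wt}(x_j))\le1+P^2Z^{4/3}+P^6Z^3.$$
Indeed, the logarithm of the left side is convex in $(\log t,\log s_1,\log s_2)$. For given $Z$ it is therefore largest when two of $t,s_1,s_2$ equal 1, and these three cases can be read off from the list of weights. Hence, for $T_1\ge R$, Lemma 8(3) gives
$$\sum_{q\asymp Q}\sum_{L\in\mathcal L_q}n_{\Lambda_L}(1/T_1)\ll X^\epsilon\Big(Q^4+Q^3\big((R/T_1)^2Z^{4/3}+(R/T_1)^6Z^3\big)\Big).\tag{7.4}$$

**Two bounds for $\mathcal I$.** For $T_0\le T_1\le T$ and $c\in\{6,7\}$, define
$$\mathcal B_c(T_1)=\frac{Q^4M^c}Z\,T_1^{11/2}\min\Big(1,\ T_1^{-7/12}+(r_0T_1^{2/3})^{-27/8}\Big),$$
$$\mathcal R_c(T_1)=Q^3M^c\Big(R^2T_1^{7/2}Z^{1/3}+R^6T_1^{-1/2}Z^2\Big).$$
We apply Proposition 6 at frequency $T_1$, with $r=\max\big(T_1^{-1},\min(r_0,T_1^{-1/2})\big)$. Since $27/8\le7/2$, the factor $\max(1,rT_1^{2/3})^{-7/2}$ is at most the minimum in the definition of $\mathcal B_c$. Also, either $r\le r_0$ or $r=1/T_1$, so (7.3) or (7.4) applies.

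First take $T_1=T$. Expand $\phi_{\mathcal S}\rho_m$ by (4.2), and use the vanishing moments of $f$. This gives
$$\mathcal I\ll X^\epsilon\big(\mathcal B_6(T)+\mathcal R_6(T)\big).\tag{7.5}$$

Alternatively, we may use positivity. Bound $|f(u)|$ by a fixed nonnegative bump function of $T_1u$, and bound $|\rho_m|$ by Lemma 7(3). Then apply Proposition 6 to the lattices
$$\Lambda'=R^{-1}g^{-1}(L\cap L'),\qquad L\in\mathcal L_q,\quad L'\in\mathcal M_m.$$
They satisfy $m^2\Lambda_L\subset\Lambda'\subset\Lambda_L$. In particular, $n_{\Lambda'}(r)\le n_{\Lambda_L}(r)$. Suppose that
$$Q^{5/4}M^2Z^{2/3}\le R.\tag{7.6}$$
Then (2.1) gives
$$n_{\Lambda'}(1)\ll\frac{X}{q^5\,[V(\mathbb Z):L']}\;n_{L^*}(q^{-5/4}).$$
By Lemmas 7(3) and 8(2), the sum of this over $q,m,L,L'$ is $O(X^{1+\epsilon}/(QM^3))$. So under (7.6), for any $T_0\le T_1\le T$,
$$\mathcal I\ll X^\epsilon\Big(\mathcal B_7(T_1)+\mathcal R_7(T_1)+\frac X{QM^3ZT_1}\Big).\tag{7.7}$$

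**The terms $\mathcal R_c$.** By (7.2), the first part of $\mathcal R_c(T_1)$ is
$$\lesssim T_*^{7/2}R^2Z_0^{1/3}\le N^{671}.$$
If $Q^3M^c\lesssim N^{168}$, then the second part is $\lesssim N^{168+426-44+146}=N^{696}$. For $c=6$ this condition holds by (7.2).

**Case 1: $Q^{3/2}M^5Z\ge N^{84}$.** By (7.2),
$$\mathcal B_6(T)\le\frac{Q^4M^6T^{11/2}}Z\lesssim\frac{T_*^{11/2}}{Q^{3/2}M^5Z}\le N^{792-84}=N^{708}.$$
So (7.5) proves (7.1).

**Case 2: $Q^{3/2}M^5Z<N^{84}$.** Raising this inequality to the powers $5/6$ and $2$ shows that (7.6) holds and that $Q^3M^7\le N^{168}$. So the terms $\mathcal R_7$ are also acceptable. Put
$$T_2=\frac{T_*}{QM^3Z},\qquad T_1=\min\big(T,\max(T_0,T_2)\big).$$
If $T_1=T$, use (7.5). Otherwise $T_1\ge T_2$, and we use (7.7), whose last term is then at most $X/T_*=N^{708}$. In both cases it remains to bound $\mathcal B_7(T_1)$.

If $T_2\le T_0$, then $T_1=T_0$, and
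$$\mathcal B_7(T_0)\le(QM^2)^4T_0^{11/2}\lesssim N^{224+484}=N^{708}.$$
If $T_2>T_0$, then $T_1\le T_2$, that is, $QM^3ZT_1\le T_*$. Hence
$$\begin{aligned}\mathcal B_7(T_1)&\le Q^4M^7T_1^{59/12}+R^{27/8}(QT_1)^{13/4}M^7Z^{5/4}\\&\le T_*^{59/12}+R^{27/8}T_*^{13/4}=N^{708}+N^{707+5/8}.\end{aligned}$$
This proves (7.1). It completes the proof of Proposition 9, and hence of Theorem 1. ∎

**Remark.** The smoothed formula (1.1) is used only to identify the main terms. For fixed $h\in C_c^\infty(\mathbb R)$, put $y(v)=\sum_{K\in\mathcal F}h(\log|D_K|-v)$. The function $\Pi(-\frac d{du})h$ is a $1$-wave, so $\Pi(\frac d{dv})y\ll e^{(\theta+\epsilon)v}$. Solving this differential equation, and using $y(v)\ll e^{(1+\epsilon)v}$, gives a substitute for (1.1). The argument of §5 then yields, without (1.1),
$$\mathcal N_\Sigma(X)=XP_1(\log X)+X^{5/6}P_2(\log X)+O(X^{59/71+\epsilon})$$
for some polynomials $P_1$ and $P_2$.
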